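\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\newtheorem*{corn}{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spc}{sp}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
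\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\iSL}{\mathit{SL}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{The prime-to-$p$ fundamental group of\\ the Lubin-Tate perfectoid space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in height at least three, every Galois covering of degree prime to $p$ of the Lubin-Tate perfectoid space comes from the tame covering of Drinfeld's symmetric space. We also show that the two spaces have the same cohomology with coefficients in such coverings below an explicit degree. The local field is arbitrary, and $p$ may divide the height. The proof deforms the action of the division algebra to the identity along polydiscs whose reductions are Artin-Schreier varieties associated to linear forms. As an application, we obtain towers of cocompact lattices in $\mathit{PU}(n-1,1)$ along which the finite quotients of order prime to $p$ do not change.
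\end{abstract}

\section*{Introduction}
We fix an integer $n \geq 2$ and a non-archimedean local field $K$, whose residue field has characteristic $p$ and cardinality $q$. Let $\cM$ be a geometric connected component of the Lubin-Tate space of height $n$ at infinite level. This perfectoid space carries commuting actions of $\iSL_n(K)$ and of the norm one group $D^1$ of the division algebra $D$ of invariant $1/n$. By the isomorphism between the Lubin-Tate and the Drinfeld towers (\cite{FGL}, \cite{SW}), the quotient $\cM/D^1$ is Drinfeld's symmetric space $\Omega \subset \bP^{n-1}$. For $m \geq 1$, we put
\[
 U^m=D^1 \cap (1+\mathfrak{p}_D^m), \qquad \Sigma_m=\cM/U^m .
\]
The covering $\Sigma_1 \to \Omega$ is cyclic of degree $(q^n-1)/(q-1)$, and $\cM \to \Sigma_1$ is a wildly ramified pro-$p$ covering.

For $n=2$, Weinstein \cite{Wei} described the geometry of $\cM$ by means of semi-stable models. For $n \geq 3$, there are two main sources of information. The first is the $\ell$-adic cohomology, which was determined in every degree by Boyer \cite{Boy} (cf.\ \cite{Dat}). The second is the study of individual affinoids around CM points by Yoshida \cite{Yos}, Boyarchenko-Weinstein \cite{BW}, Imai-Tsushima \cite{IT}, Tokimoto \cite{Tok} and Onishi \cite{Oni}, which Takaya \cite{Tak} extended to other groups. The affinoids occupy a small part of $\cM$, and the cohomology does not control non-abelian coverings. Scholze-Weinstein \cite[7.3]{SW} studied finite \'etale coverings of $\Omega$, but under the assumption that they are equivariant for the whole group.

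In this paper, we determine all the Galois coverings of $\cM$ of degree prime to $p$ in terms of $\Omega$. By a $p'$-group we mean a finite group of order prime to $p$. A $p'$-local system is a locally constant sheaf of abelian $p'$-groups whose monodromy group is a $p'$-group. Let $n_0$ be the largest proper divisor of $n$, and put
\[
 c=n-n_0 .
\]
Thus $c \geq 2$ exactly when $n \geq 3$, and $c=n-1=\dim \cM$ if $n$ is a prime number. Our main result is as follows.

\begin{thmn}
Let $m \geq 1$, let $G$ be a closed subgroup of $\iSL_n(K)$, and let $\rho$ be one of the projections
\[
 [\cM/G] \to [\Sigma_m/G], \qquad [\Sigma_m/G] \to [\Sigma_1/G] .
\]
\begin{itemize}
\item If $n \geq 3$, then $\rho^*$ is an equivalence between the categories of $H$-torsors for every $p'$-group $H$.
\item For every $p'$-local system $L$ on the target of $\rho$, the map $\rho^*$ is bijective on $H^i(-,L)$ for $i<c$.
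\end{itemize}
In particular, for $n \geq 3$ the maximal prime-to-$p$ quotients of the fundamental groups form an exact sequence
\[
 1 \to \pi_1^{(p')}(\cM) \to \pi_1^{(p')}(\Omega) \to D^1/U^1 \to 1 .
\]
\end{thmn}

This is proved in Theorem \ref{main} and Corollary \ref{pi1}. It says that, away from $p$, the wild part of the tower changes the \'etale homotopy type only from degree $c$ on. The bound is the one suggested by \cite{Boy} and \cite{Dat}, where $U^1$ first acts non-trivially on the $\ol{\bQ}_{\ell}$-cohomology in degree $c$. Our proof is local and does not use these results.

For a compact open subgroup $G$, the theorem concerns the Lubin-Tate spaces of finite level. For a lattice $G$, it has a consequence in complex hyperbolic geometry. Assume that $K$ has characteristic zero, and let $\Gamma \subset \iSL_n(K)$ be a torsion-free cocompact lattice. The quotients $\Sigma_m/\Gamma$ are projective varieties, and over $\mathbb{C}$ they are quotients of the ball by lattices
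\[
 \mathit{PU}(n-1,1) \supset \Lambda_1 \supset \Lambda_2 \supset \cdots
 \qquad \textrm{with} \quad \Lambda_1/\Lambda_m \simeq U^1/U^m .
\]
These include the congruence towers of the unitary Shimura varieties uniformized by $\Omega$ in \cite{RZ} and \cite{Var}.

\begin{corn}
Assume that $n \geq 3$. Then every homomorphism from $\Lambda_m$ to a $p'$-group extends uniquely to $\Lambda_1$. If moreover $n$ is a prime number, the torsion subgroup of $H_i(\Lambda_m,\bZ[1/p])$ is independent of $m$ for every $i$.
\end{corn}

This is a non-abelian and integral counterpart of the known vanishing theorems for first Betti numbers of such lattices (cf.\ \cite{SS}, \cite{Clo}). We obtain nothing about coverings of degree divisible by $p$, so the corollary does not decide the congruence subgroup problem for these lattices. Nor do we construct semi-stable models for $n \geq 3$.

The idea of the proof is that an element $a \in U^m$ is homotopic to the identity of $\Sigma_{m+1}$ outside a locus of codimension at least $c$. Through each point of $\Sigma_m$ we construct a polydisc, over which the covering $\Sigma_{m+1}$ has good reduction and is given by linear Artin-Schreier equations. The covering is again a polydisc, and hence joins the point to its translate by $a$, unless the reduction of the Gross-Hopkins period lies in an eigenspace of an element of $D$. For $m=1$, the exceptional locus is the finite set below the CM points used in \cite{IT}. A theorem of Hartogs type then allows us to ignore the exceptional locus.

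The principle that a wild covering becomes a linear Artin-Schreier covering on a tube of the right radius comes from the ramification theory of Abbes-Saito \cite{AS}. Related computations around CM points are made in \cite{BW}, \cite{IT} and \cite{Tak}, whereas we need them around every point. Ivanov-Weinstein \cite{IW} showed that the locus without extra endomorphisms is cohomologically smooth. The use of perversity along a period map follows Caraiani-Scholze \cite{CS}.

In Section \ref{LT}, we recall the description of $\cM$ by period matrices and the fundamental domain of Gross-Hopkins. In Section \ref{Fam}, we construct the family of polydiscs. It rests on a linear estimate, Proposition \ref{lin}, whose proof is postponed to Subsection \ref{PrLin}. In Section \ref{ASv}, we study the connected components of the reductions. In Section \ref{Cov}, we prove the main theorem. In Section \ref{App}, we apply it to ball quotients.

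\subsection*{Notation}
Let $\bfC$ be a completed algebraic closure of $K$, and $k$ its residue field. We fix a uniformizer $\varpi$ of $K$ and an element $\zeta \in \bfC^{\flat}$ with $\zeta^{\sharp}=\varpi$. We also fix compatible powers $\zeta^s$ for $s \in \bQ$, and put $\varpi^s=(\zeta^s)^{\sharp}$. Spaces over $\bfC$ are regarded as v-sheaves on the category of perfectoid spaces over $\bfC$ as in \cite{Sch}. We write $\bD^d$ for the closed unit polydisc of dimension $d$, and $\Tors(S,H)$ for the category of $H$-torsors on $S$.

Let $S=\Spa(R,R^+)$ be an affinoid perfectoid space over $\bfC$. For $a \in R$ or $a \in R^{\flat}$, let $v(a)$ be the infimum of the valuations of $a$ at the points of $S$ of rank one, normalized by $v(\varpi)=v(\zeta)=1$. We put $\ol{R}=R^{\circ}/R^{\circ\circ}=R^{\flat\circ}/R^{\flat\circ\circ}$. The entries of vectors are indexed by $1,\ldots,n$, and subscripts are read modulo $n$.

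\section{Lubin-Tate perfectoid space}\label{LT}
\subsection{Period matrices}
Let $S=\Spa(R,R^+)$ be as above. We write $W(-)$ for the $\cO_K$-Witt vectors, which are the power series in $\varpi$ if $K$ has characteristic $p$. We put
\[
 \cY_S=\Spa W(R^{\flat +}) \setminus \{\varpi[\zeta]=0\}, \qquad
 B_S=\cO(\cY_S), \qquad \xi=\varpi-[\zeta] .
\]
Let $\varphi$ be the $q$-th power Frobenius. The divisor $\xi=0$ is $S$, and we write $\theta$ for the restriction of functions to it. We use the following facts from \cite[II.1 and II.2]{FS}.
\begin{itemize}
\item The functor $S \mapsto B_S$ is a v-sheaf. The ring $B_S^{\varphi^j=1}$ consists of the continuous maps from $|S|$ to the unramified extension of $K$ of degree $j$.
\item There is an element $t \in B_{\Spa \bfC}$ with $\varphi(t)=(-1)^{n-1}\varpi t$ whose divisor is the sum of the divisors $\varphi^i(\xi)=0$ for $i \in \bZ$.
\end{itemize}
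Hence, a $\varphi$-equivariant matrix with entries in $B_S[1/t]$ has entries in $B_S$ as soon as it has no pole along $\xi$. We put
\[
 \Pi=\begin{pmatrix} 0 & I_{n-1} \\ \varpi & 0 \end{pmatrix} \in M_n(K) .
\]
Then $\Pi \diag(f_1,\ldots,f_n)\Pi^{-1}=\diag(f_2,\ldots,f_n,f_1)$. We realize $D$ as the algebra of the matrices $a \in M_n(\widehat{K}^{\mathrm{ur}})$ such that $\varphi(a)=\Pi a\Pi^{-1}$. It has $\Pi$ as a uniformizer. By the first fact, the solutions of the same equation in $M_n(B_S)$ are the continuous maps $|S| \to D$.

The Lubin-Tate perfectoid space is given by
\begin{equation}\label{Mdef}
 \cM(S)=\{X \in M_n(B_S) \mid \varphi(X)=\Pi X,\ \det X=t\}
\end{equation}
for a suitable choice of $t$ (cf.\ \cite[Section 2]{Wei}, \cite[Theorem 6.4.1]{SW}). In the coordinates of \cite[1.1]{IT}, the $j$-th column of $X$ has the first entry $\sum_{i \in \bZ}[X_j^{q^{ni}}]\varpi^{-i}$, and $\det X=t$ is the equation $\delta(X_1,\ldots,X_n)=t$. The space $\cM$ is exhausted by the affinoid perfectoid subspaces on which all $|X_j|$ are at most a given constant less than $1$. It is connected by \cite{Str}. The groups $D^1$ and $\iSL_n(K)$ act on it by left and right multiplication respectively.

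We put $U_D^m=1+\Pi^m\cO_D$, $\Delta_m=U^m/U^{m+1}$ and
\[
 F=\{(b_l) \in k^n \mid b_l^q=b_{l+1} \textrm{ for all } l\} \simeq \bF_{q^n} .
\]
We identify $F$ with $U_D^m/U_D^{m+1}$ by sending $(b_l)$ to $1+\diag([b_l^q])_l\,\Pi^m$. Recall that
\begin{equation}\label{norm}
 \Nrd(U_D^m)=1+\varpi^{\lceil m/n\rceil}\cO_K, \qquad
 \Delta_m=
 \begin{cases}
  F & \textrm{if $n \nmid m$},\\
  \{b \in F \mid \sum_l b_l=0\} & \textrm{if $n \mid m$}
 \end{cases}
\end{equation}
(cf.\ \cite{Rie}).

\subsection{Period maps and fundamental domains}
For $X \in \cM(S)$, the matrix $\theta(X)$ has corank one everywhere, since $\det X$ has a simple zero along $\xi$. Its kernel on column vectors defines the $D^1$-torsor $\cM \to \Omega$. Its kernel on row vectors defines an $\iSL_n(K)$-torsor
\[
 w=(w_1:\cdots:w_n) \colon \cM \to \bP^{n-1}_{\bfC}
\]
(cf.\ \cite{FGL}, \cite[Sections 6 and 7]{SW}). The quotient $\cM/\iSL_n(\cO_K)$ is the open polydisc with the Lubin-Tate parameters $u_1,\ldots,u_{n-1}$ as coordinates, and $w$ induces the Gross-Hopkins period map on it. We use the following theorem.

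\begin{thm}[{\cite[Section 23]{GH}}]\label{GH}
The period map restricts to an isomorphism from the closed polydisc $\{|u_j| \leq |\varpi|^{1-j/n}\}_{1 \leq j \leq n-1}$ onto the closed polydisc $\{|w_{j+1}/w_1| \leq |\varpi|^{-j/n}\}_{1 \leq j \leq n-1}$.
\end{thm}

We put $\omega_j=\varpi^{j/n}w_j$. These coordinates define a smooth formal model of $\bP^{n-1}_{\bfC}$. For an open subset $V \subset \bP_k^{n-1}$ of its special fiber, let $]V[\ \subset \bP_{\bfC}^{n-1}$ be the inverse image of $V$ under the specialization map. We write
\[
 \spc \colon |\cM| \to \bP_k^{n-1}
\]
for the composite of $w$ and the specialization map, and put $\cM_V=\spc^{-1}(V)$. In the coordinates $\omega_j$, the matrix $\Pi$ is $\varpi^{1/n}$ times a cyclic permutation. Therefore $\spc$ is invariant under $U^1$. We put $V_j=\{\omega_j \neq 0\} \subset \bP_k^{n-1}$, and say that $V$ is standard if it is the intersection of a non-empty family of the $V_j$.

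\begin{defn}
A block over a standard open subset $V$ is a non-empty quasi-compact open and closed subspace of $\cM_V$.
\end{defn}

\begin{lem}\label{block}
For a standard open subset $V$, the space $\cM_V$ is a disjoint union of blocks. Every block is affinoid perfectoid, and is a cofiltered limit of finite \'etale coverings of $]V[$.
\end{lem}
\begin{proof}
The automorphism $X \mapsto \Pi X\Pi^{-1}$ permutes the $\cM_{V_j}$ cyclically, so we may assume that $V \subset V_1$. Let $N_0 \subset \cM$ be the inverse image of the first polydisc in Theorem \ref{GH}. It is an $\iSL_n(\cO_K)$-torsor over $]V_1[$, and $\cM_{V_1}$ is a disjoint union of $\iSL_n(K)$-translates of $N_0$. Being quasi-compact, $N_0$ lies in one of the affinoid perfectoid subspaces that exhaust $\cM$, and it is a rational subset there. Hence $N_0$ and its rational subset $N_0 \cap \cM_V$ are affinoid perfectoid. A block is an open and closed subspace of a finite union of translates of $N_0 \cap \cM_V$, and this gives the claim.
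\end{proof}

\section{Families of polydiscs}\label{Fam}
\subsection{Gauss valuations}
For $\tau \in \bQ_{>0}$, let $\cY_{S,\tau} \subset \cY_S$ be the circle $|\varpi|=|[\zeta]|^{\tau}$. If $S$ is a point of rank one, the Gauss valuation of this circle is given by
\[
 v_{\tau}\Bigl(\sum_i[a_i]\varpi^i\Bigr)=\inf_i\Bigl(i+\frac{v(a_i)}{\tau}\Bigr) .
\]
It extends to $B_S[1/t]$ and depends continuously on $\tau$. For general $S$, we define $v_{\tau}$ as the infimum over the points of rank one. The ring $B_S$ is complete for the family $(v_{\tau})_{\tau}$, and we have $v_{\tau}(\varphi(f))=v_{\tau/q}(f)$. The divisor $\varphi^i(\xi)=0$ lies on the circle with $\tau=q^i$. Hence we have
\begin{equation}\label{max}
 v(\theta(f)) \geq v_1(f)
\end{equation}
for every $f \in B_S[1/t]$ without a pole along $\xi$. Note also that $v_1(\xi)=1$.

For a matrix $A$, a column vector $y$ and a row vector $z$, we put
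\begin{gather*}
 v(A)=\min_{i,j}\Bigl(v(A_{ij})+\frac{j-i}{n}\Bigr),\\
 v(y)=\min_i\Bigl(v(y_i)-\frac{i}{n}\Bigr), \qquad
 v(z)=\min_j\Bigl(v(z_j)+\frac{j}{n}\Bigr),
\end{gather*}
and similarly for $v_{\tau}$. The value on a product is at least the sum of the values on the factors. Multiplication by $\Pi$ adds $1/n$, and $v_{\tau}$ restricts to the valuation of $D$.

We call $S$ a product of points if $R^+=\prod_i C_i^+$ and $R=R^+[1/\varpi]$ for a family of geometric points $\Spa(C_i,C_i^+)$ over $\bfC$. Such spaces form a basis of the v-topology. For them, the map $\sharp \colon R^{\flat} \to R$ is surjective, and every monic polynomial over $R^{\flat\circ}$ has a root.

We fix a rational number $\tau_0$ with $1<\tau_0<q$. The next proposition is a quantitative form of the vanishing of $H^1(\cO)$ on the Fargues-Fontaine curve (cf.\ \cite{FF}).

\begin{prop}\label{lin}
Let $S$ be a product of points and $m \in \bZ$. Let $P \in M_n(R)$ satisfy $v(P) \geq m/n$, and write $P=\sum_{j=m}^{m+n-1}\diag(c_{l,j})_l\,\Pi^j$. Then there are $A \in M_n(t^{-1}B_S)$ and $\alpha_1,\ldots,\alpha_n \in R^{\flat\circ}$ with the following properties.
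\begin{enumerate}
\item We have $\varphi(A)=\Pi A\Pi^{-1}$, $\theta(\xi A/\varpi)=P$ and $v_{\tau}(A) \geq m/n$ for all $\tau$.
\item We have $v_{\tau_0}(A-\diag([\alpha_l])_l\,\Pi^m)>m/n$, and $\alpha_l-\alpha_{l+1}^{1/q}=-c_{l,m}$ in $\ol{R}$.
\end{enumerate}
\end{prop}
\noindent
The proof is given in Subsection \ref{PrLin}.

\subsection{Construction of the family}\label{Const}
Let $m \geq 1$, and let $N$ be a block over $V$. We choose $j_0$ with $V \subset V_{j_0}$ and normalize $w$ by $\omega_{j_0}=1$. Then $\omega_j \in \cO^+(N)$ for all $j$. We put
\[
 \bB=\Bigl\{(X,\eta) \in N \times \bD^n \Bigm| \sum_l\omega_l\eta_l=0\Bigr\} \simeq N \times \bD^{n-1} .
\]
Let $\cA \to \bB$ be the covering defined by
\begin{equation}\label{AS}
 b_l^q-b_{l+1}=\omega_{l+m}\eta_l \qquad (1 \leq l \leq n).
\end{equation}
These equations define a finite \'etale algebra over $\cO^+$. The action of $F$ on its reduction by translation lifts uniquely, and makes $\cA$ an $F$-torsor over $\bB$.

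\begin{thm}\label{family}
There are a $U^m$-torsor $\cT \to \bB$, a trivialization of $\cT$ over the zero section $N \subset \bB$, and a $U^m$-equivariant morphism $h \colon \cT \to \cM_V$ with the following properties.
\begin{enumerate}
\item Over the zero section, $h$ is the action map $U^m \times N \to \cM_V$.
\item The $\Delta_m$-torsor $\cE=\cT/U^{m+1}$ has a $\Delta_m$-equivariant open and closed immersion into $\cA$ over $\bB$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{block}, we can choose lifts $\wt{\omega}_j \in W(\cO^{\flat +}(N))$ of $\omega_j$ with $\wt{\omega}_{j_0}=1$. We fix them, and put $\wt{w}=([\zeta^{-j/n}]\wt{\omega}_j)_j$.

Let $(X,\eta) \in \bB(S)$ for an affinoid perfectoid space $S$. We take lifts $\wt{\eta}_i \in W(R^{\flat +})$ of $\eta_i$ such that $\sum_i\wt{\omega}_i\wt{\eta}_i=0$. Let $\wt{y}$ be the column vector $([\zeta^{(m+i)/n}]\wt{\eta}_i)_i$. We put
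\[
 y=\theta(\wt{y}), \qquad u=1+\frac{\varpi}{\xi}\,\wt{y}\wt{w} .
\]
Since $\wt{w}\wt{y}=0$, we have $\det u=1$, $u^{-1}=1-(\varpi/\xi)\wt{y}\wt{w}$ and $\wt{w}u=\wt{w}$. We have also
\begin{equation}\label{size}
 v_1(\wt{w}) \geq 0, \qquad v_1(\wt{y}) \geq m/n, \qquad v_1(u-1) \geq m/n .
\end{equation}
We define the fiber of $\cT(S)$ over $(X,\eta)$ to be the set of the matrices $g \in M_n(t^{-1}B_S)$ such that
\begin{itemize}
\item[(a)] $\varphi(g)=\Pi g\Pi^{-1}$,
\item[(b)] $gu$ has no pole along $\xi$,
\item[(c)] $v_{\tau}(g-1) \geq m/n$ for all $\tau$,
\item[(d)] $\det g=1$.
\end{itemize}
Another choice of the $\wt{\eta}_i$ adds to $\wt{y}$ a vector $\xi y'$ with $\wt{w}y'=0$. This multiplies $u$ on the right by $1+\varpi y'\wt{w} \in \iSL_n(B_S)$, and does not affect (b). So $\cT$ is a well-defined v-sheaf, on which $U^m$ acts by left multiplication. If $g$ and $g'$ lie in the same fiber, then $g'g^{-1}=(g'u)(gu)^{-1}$ has no pole along $\xi$. By (a) it is a continuous map $|S| \to D$, which takes values in $U^m$ by (c) and (d). Over the zero section, we have the section $g=1$.

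To see that $\cT$ is a torsor, it remains to show that the fiber is non-empty when $S$ is a product of points. Assume that $A \in M_n(t^{-1}B_S)$ satisfies $\theta(\xi A/\varpi)=zw$ for a column vector $z$. Then $A=(\varpi/\xi)\wt{z}\wt{w}+A'$ for a lift $\wt{z}$ of $z$ and a matrix $A'$ without a pole along $\xi$. Hence $A\wt{y}$ has no pole along $\xi$. The formula
\[
 (1+A)u=1+A+\frac{\varpi}{\xi}(\wt{y}+A\wt{y})\wt{w}
\]
shows that $1+A$ satisfies (b) if
\begin{equation}\label{fix}
 z+y+\theta(A\wt{y})=0 .
\end{equation}
We solve this by iteration. Put $z_1=-y$. Given $z_j$ with $v(z_j) \geq jm/n$, we apply Proposition \ref{lin} to $z_jw$ and the integer $jm$. We obtain a matrix $A_j$, and put $z_{j+1}=-\theta(A_j\wt{y})$. Then $v(z_{j+1}) \geq (j+1)m/n$ by \eqref{max} and \eqref{size}. The series $A=\sum_jA_j$ and $z=\sum_jz_j$ converge and satisfy \eqref{fix}. So $g_0=1+A$ satisfies (a), (b) and (c). Its determinant is $\varphi$-invariant and has no pole along $\xi$. It is therefore a continuous map $|S| \to K$, and takes values in $1+\varpi^{\lceil m/n\rceil}\cO_K$ by (c). By \eqref{norm}, and since a surjection of profinite groups has a continuous section, we can achieve (d) by multiplying $g_0$ on the left by a continuous map $|S| \to U_D^m$. Thus $\cT$ is a $U^m$-torsor.

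Next, we put $h(X,\eta,g)=gX$. The matrix $u^{-1}X$ has no pole along $\xi$, because $\theta(\wt{w}X)=0$. The same is then true for $gX=(gu)(u^{-1}X)$, so $gX \in \cM(S)$ by (a) and (d). The row vector $w$ kills $\theta(u^{-1}X)$. Hence the period of $gX$ is $w\,\theta(gu)^{-1}$. We have $v(\theta(gu)-1) \geq m/n$ by (c), \eqref{max} and \eqref{size}. In the coordinates $\omega_j$, this means that $\theta(gu)$ is congruent to $1$ modulo $\varpi^{m/n}R^{\circ}$. So $X$ and $gX$ have the same image under $\spc$, and $h$ takes values in $\cM_V$. The equivariance of $h$ and the property 1 are clear.

Finally, we prove the property 2. Let $S$ again be a product of points. If $l' \in \{1,\ldots,n\}$ is congruent to $l+m$, the $(l,l')$-entries of $yw$ and $\Pi^m$ are $\varpi^{(m+l-l')/n}\eta_l\omega_{l'}$ and $\varpi^{(m+l-l')/n}$ respectively. So $P=z_1w$ has $c_{l,m}=-\omega_{l+m}\eta_l$. The matrices $A_j$ for $j \geq 2$ have valuation at least $2m/n$. Therefore, Proposition \ref{lin}.2 gives $\alpha_l \in R^{\flat\circ}$ such that
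\begin{equation}\label{lead}
 v_{\tau_0}\bigl(g-1-\diag([\alpha_l])_l\,\Pi^m\bigr)>\frac{m}{n}, \qquad
 \alpha_l-\alpha_{l+1}^{1/q}=\omega_{l+m}\eta_l \quad \textrm{in } \ol{R}
\end{equation}
for $g=g_0$. Left multiplication by an element of $U_D^m$ with class $(b_l) \in F$ adds $b_l^q$ to $\alpha_l$. Hence there are $\alpha_l$ satisfying \eqref{lead} for every $g$ in the fiber of $\cT(S)$. Their classes in $\ol{R}$ are determined by $g$. The classes of the $\alpha_l^{1/q}$ form a solution of \eqref{AS} in $\ol{R}$, which lifts uniquely to $R^{\circ}$ by Hensel's lemma. This construction is functorial in $S$, and defines a $\Delta_m$-equivariant morphism $\cE \to \cA$ over $\bB$. It is an open and closed immersion, because $\cE$ and $\cA$ are torsors under $\Delta_m \subset F$ and $F$.
\end{proof}

\subsection{Proof of Proposition \ref{lin}}\label{PrLin}
We put $Q=q^n$, and treat first a single entry.

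\begin{lem}\label{scalar}
Let $S$ be a product of points, let $s \in \bQ$ satisfy $-1<s \leq 0$, and let $\gamma \in R^{\flat}$ satisfy $v(\gamma) \geq s$. Then there is $f \in t^{-1}B_S$ with the following properties.
\begin{enumerate}
\item We have $\varphi^n(f)=f$, $\theta(\xi f/\varpi)=\gamma^{\sharp}$ and $v_{\tau}(f) \geq s$ for all $\tau$. Further, $f$ has no pole along $\varphi^i(\xi)$ unless $n \mid i$.
\item If $s<0$, we have $v_{\tau}(f)>s$ for $1<\tau<Q$.
\item If $s=0$, there is $\beta \in R^{\flat\circ}$ such that $\beta-\beta^{1/Q}=-\gamma$ and $v_{\tau}(f-[\beta])>0$ for $1<\tau<Q$.
\end{enumerate}
\end{lem}
\begin{proof}
We put $T=[\gamma\zeta]/\xi$, so that $\theta(\xi T/\varpi)=\gamma^{\sharp}$. Let $J \subset W(R^{\flat})$ be the set of the elements $\sum_{i \geq 0}[a_i]\varpi^i$ with $v(a_i) \geq s-i$ for all $i$. This is an additive subgroup, which is closed for the $\varpi$-adic topology. It is stable under $\varphi^{-1}$, since $s-i \leq 0$. It contains $T=-\sum_{i \geq 0}[\gamma\zeta^{-i}]\varpi^i$.

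For $e \in R^{\flat}$ with $v(e) \geq s-i$, the equation $a-a^{1/Q}=e$ has a solution with $v(a) \geq s-i$. By successive approximation modulo powers of $\varpi$, we obtain $f_- \in J$ such that
\begin{equation}\label{minus}
 f_--\varphi^{-n}(f_-)=T .
\end{equation}
Let $[\beta]$ be its constant term. Then $\beta-\beta^{1/Q}=-\gamma$. The series $f_-$ converges on the region $\tau>1$, and we have
\begin{equation}\label{estminus}
 v_{\tau}(f_-) \geq \frac{s}{\tau}, \qquad
 v_{\tau}(f_--[\beta]) \geq 1+\frac{s-1}{\tau}
\end{equation}
there. Since $\varphi^{-n}(f_-)$ converges for $\tau>1/Q$, a repeated use of \eqref{minus} extends $f_-$ to a meromorphic function on $\cY_S$. It has at most simple poles along $\varphi^{-ni}(\xi)$ for $i \geq 0$ and no others, and $f_--T$ has no pole along $\xi$.

We put $f_+=\sum_{i \geq 1}\varphi^{ni}(T)$. For $\tau \leq Q^i$, we have
\begin{equation}\label{estplus}
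 v_{\tau}(\varphi^{ni}(T)) \geq (1+s)\frac{Q^i}{\tau}-1 .
\end{equation}
As $1+s>0$, the series converges to a meromorphic function with at most simple poles along $\varphi^{ni}(\xi)$ for $i \geq 1$ and no others. We have $\varphi^{-n}(f_+)=f_++T$. So $f=f_-+f_+$ is invariant under $\varphi^n$ and has the required poles and residue. The claims 2 and 3 follow from \eqref{estminus} and \eqref{estplus}. They give $v_{\tau}(f) \geq s$ for $1<\tau<Q$, and hence for all $\tau$ by periodicity and continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
The assumption means that $v(c_{i,j}) \geq (m-j)/n$. We take $\gamma_{i,j} \in R^{\flat}$ with $\gamma_{i,j}^{\sharp}=c_{i,j}$. Lemma \ref{scalar} for $s=(m-j)/n$ gives functions $f_{i,j}$, and also elements $\beta_i$ for $j=m$. Let $e(l,i)$ be the integer congruent to $l-i$ modulo $n$ with $-n<e(l,i) \leq 0$. We put
\[
 A=\sum_{j=m}^{m+n-1}\diag\Bigl(\sum_{i=1}^n\varphi^{e(l,i)}(f_{i,j})\Bigr)_l\,\Pi^j,
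 \qquad
 \alpha_l=\sum_{i=1}^n\beta_i^{q^{e(l,i)}} .
\]
The Frobenius sends the $l$-th diagonal entry to the $(l+1)$-th one, and only the term with $i=l$ can have a pole along $\xi$. This gives the property 1.

We have $v_{\tau_0}(\varphi^e(f))=v_{\tau_0q^{-e}}(f)$, and $1<\tau_0q^{-e}<Q$ for $-n<e \leq 0$. Further, the Teichm\"uller map is additive modulo $\varpi W(R^{\flat\circ})$. So the inequality in the property 2 follows from Lemma \ref{scalar}.2 and \ref{scalar}.3. Finally, we have $e(l+1,i)=e(l,i)+1$ for $i \neq l$, while $e(l,l)=0$ and $e(l+1,l)=1-n$. Hence
\[
 \alpha_l-\alpha_{l+1}^{1/q}=\beta_l-\beta_l^{1/Q}=-\gamma_{l,m} . \qedhere
\]
\end{proof}

\section{Connected components of Artin-Schreier variety}\label{ASv}
Let $m \geq 1$. For $\lambda \in F$, we define an endomorphism $T_{\lambda}$ of $k^n$ by
\[
 T_{\lambda}((\omega_l)_l)=(\lambda_{l+1}\omega_{l+m})_l .
\]
It is a scalar if and only if either $\lambda=0$, or $n \mid m$ and $\lambda_1 \in \bF_q$. Let $Z_m \subset \bP_k^{n-1}$ be the union of the projectivized eigenspaces of those $T_{\lambda}$ that are not scalars. This is a finite union of linear subspaces.

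\begin{lem}\label{codim}
The codimension of $Z_m$ in $\bP_k^{n-1}$ is at least $c$.
\end{lem}
\begin{proof}
We show that an eigenspace of a non-scalar $T_{\lambda}$ has dimension at most $n_0$. If $n \nmid m$, all the $\lambda_l$ are non-zero. Then the entry $\omega_l$ of an eigenvector determines $\omega_{l+m}$, and the dimension is at most $\gcd(m,n) \leq n_0$. If $n \mid m$, then $T_{\lambda}$ is diagonal, and each eigenvalue has the multiplicity $n/[\bF_q(\lambda_1):\bF_q] \leq n_0$.
\end{proof}

We keep the notation of Subsection \ref{Const}, and put
\[
 N^{\circ}=N \cap \spc^{-1}(V \setminus Z_m) .
\]
This is a quasi-compact open subspace of $N$, which depends on $m$.

\begin{prop}\label{disc}
The fiber of $\cE \to N$ over a geometric point $\Spa(C',\cO_{C'})$ of $N^{\circ}$ is isomorphic to $\bD^{n-1}_{C'}$.
\end{prop}
\begin{proof}
Let $k'$ be the residue field of $C'$, and $\ol{\omega} \in k'^n$ the reduction of the period. The equations \eqref{AS} give a smooth affine formal model of the fiber of $\cA$. Its reduction is the variety $\ol{\cA}$ defined by
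\[
 \sum_l\ol{\omega}_l\eta_l=0, \qquad
 b_l^q-b_{l+1}=\ol{\omega}_{l+m}\eta_l \quad (1 \leq l \leq n)
 \qquad \textrm{in } \bA_{k'}^{2n} .
\]
This is a smooth closed subgroup of $\mathbb{G}_{\mathrm{a}}^{2n}$ of dimension $n-1$. Each of its connected components is therefore isomorphic to $\bA_{k'}^{n-1}$. By lifting coordinates, we see that each connected component of the fiber of $\cA$ is a closed polydisc. By Theorem \ref{family}.2, it now suffices to show that the monodromy group of the $F$-torsor $\ol{\cA}$ over the hyperplane $\sum_l\ol{\omega}_l\eta_l=0$ equals $\Delta_m$.

Fix a non-trivial character $\psi$ of $\bF_q$. The characters of $F$ are $\psi_{\lambda}(b)=\psi(\sum_l\lambda_lb_l)$ for $\lambda \in F$. The function $z=\sum_l\lambda_lb_l$ on $\ol{\cA}$ satisfies
\[
 z^q-z=\sum_l\lambda_{l+1}\ol{\omega}_{l+m}\eta_l .
\]
Hence $\psi_{\lambda}$ is trivial on the monodromy group if and only if the linear form on the right vanishes on the hyperplane, that is, if and only if $\ol{\omega}$ is an eigenvector of $T_{\lambda}$. Since $\ol{\omega}$ does not lie in $Z_m$, this happens exactly when $T_{\lambda}$ is a scalar. By \eqref{norm}, it happens exactly when $\psi_{\lambda}$ is trivial on $\Delta_m$.
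\end{proof}

\section{Coverings and cohomology}\label{Cov}
\subsection{Preliminary}
We use freely that finite \'etale coverings and \'etale cohomology commute with cofiltered limits of spatial diamonds (\cite[Propositions 11.23 and 14.9]{Sch}). Let $H$ be a $p'$-group.

\begin{lem}\label{homotopy}
Let $S$ be a spatial diamond over $\bfC$, and $E$ a finite \'etale covering of $S \times \bD^d$. Assume that $f \colon E \to S$ has a section $\sigma$, and that its fibers over the geometric points of rank one are closed polydiscs.
\begin{enumerate}
\item For an $H$-torsor $\cP$ on $E$, there is a unique isomorphism $f^*\sigma^*\cP \simeq \cP$ that is the identity along $\sigma$.
\item For a $p'$-local system $L$ on $S$, the map $f^* \colon H^i(S,L) \to H^i(E,f^*L)$ is bijective for all $i$.
\end{enumerate}
\end{lem}
\begin{proof}
We have to show that $f_*\Isom(f^*\sigma^*\cP,\cP) \to \Isom(\sigma^*\cP,\sigma^*\cP)$ and $L \to Rf_*f^*L$ are isomorphisms. By passage to the limit, the stalks are computed on the fibers over geometric points $\Spa(C',C'^+)$. Such a fiber is $\Spa(A,A^+)$ with $A \simeq C'\langle T_1,\ldots,T_d\rangle$. Its finite \'etale coverings and its cohomology with finite constant coefficients depend only on $A$ (cf.\ \cite[3.2]{Hub}). So it suffices to know that $\bD_{C'}^d$ has no non-trivial $H$-torsor and no higher cohomology with coefficients in an abelian $p'$-group. For $d=1$, this follows from \cite[Theorem 6.3.2]{Ber} and the fact that an affinoid curve has cohomological dimension at most one for these coefficients. This proves the lemma for $d=1$. Applying that case to the projections $\bD^j \to \bD^{j-1}$, we obtain the assertion on $\bD_{C'}^d$ for every $d$.
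\end{proof}

\begin{lem}\label{Hartogs}
Let $N$ be a block over $V$, let $m \geq 1$, and define $N^{\circ}$ as in Section \ref{ASv}.
\begin{enumerate}
\item The subspace $N^{\circ}$ meets every non-empty open and closed subspace of $N$.
\item Let $L$ be a locally constant sheaf of abelian $p'$-groups on $N$. Then $H^i(N,L) \to H^i(N^{\circ},L)$ is injective for $i<c$ and bijective for $i<c-1$.
\item If $n \geq 3$, every section over $N^{\circ}$ of a finite \'etale covering of $N$ extends uniquely to $N$.
\end{enumerate}
\end{lem}
\begin{proof}
A non-empty open and closed subspace of $N$ is a block. It surjects onto the connected space $]V[$ by Lemma \ref{block}. This gives the claim 1.

We prove the claim 2. By Lemma \ref{block} and passage to the limit, we may replace $N$ by a finite \'etale covering of $]V[$. Taking the direct image, we may then replace it by $]V[$ itself. Let $R\Psi(L)$ be the derived direct image of $L$ under the specialization map $]V[\ \to V$. We have to show that
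\begin{equation}\label{support}
 H^i_{Z_m \cap V}(V,R\Psi(L))=0 \qquad \textrm{for } i<c .
\end{equation}
We may assume that $L$ is a sheaf of $\bF_{\ell}$-vector spaces for a prime number $\ell \neq p$. Lift $V$ to a smooth affine scheme over $\cO_{\bfC}$. By \cite[Proposition 5.4.53]{GR}, the sheaf $L$ comes from a locally constant sheaf on the generic fiber of an \'etale neighborhood of $V$ in this scheme. By \cite[Theorem 3.5.13]{Hub}, the complex $R\Psi(L)$ is its complex of algebraic nearby cycles. Nearby cycles preserve perversity (\cite[Corollaire 4.5]{Ill}; see \cite[Section 6]{HS} for the base $\cO_{\bfC}$). So $R\Psi(L)[n-1]$ is perverse, and the group in \eqref{support} vanishes for $i<n-1-\dim Z_m$. We conclude by Lemma \ref{codim}.

For the claim 3, we apply the claim 2 with $i=0$ to the direct image of $\bF_{\ell}$ from the covering. Since $c \geq 2$, every open and closed subspace of the covering over $N^{\circ}$ extends uniquely over $N$. The extension of a section has degree one over $N$ by the claim 1.
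\end{proof}

\subsection{Descent on a block}
\begin{prop}\label{local}
Let $N$ be a block over $V$.
\begin{enumerate}
\item The subspace $N$ is stable under $U^1$. We put $N_r=N/U^r$ for $r \geq 1$.
\item For a $p'$-local system $L$ on $N_r$, the map $H^i(N_r,L) \to H^i(N,L)$ is injective for all $i$ and bijective for $i<c$.
\item The functor $\Tors(N_r,H) \to \Tors(N,H)$ is fully faithful. It is an equivalence if $n \geq 3$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume for the moment that $N$ is stable under $U^{m+1}$ for some $m \geq 1$. Let $f \colon \cE^{\circ} \to N^{\circ}$ be the restriction of $\cE \to N$. For $a \in U^m$, the trivialization over the zero section gives a section $\sigma_a$ of $f$. The morphism $h$ induces $\ol{h} \colon \cE^{\circ} \to \cM_V/U^{m+1}$, and we have
\begin{equation}\label{ends}
 \ol{h}(\sigma_a(X))=aX \bmod U^{m+1} .
\end{equation}
The subspace $N_{m+1}$ is open and closed in $\cM_V/U^{m+1}$ and contains the image of $\ol{h}\sigma_1$. The geometric fibers of $f$ are connected by Proposition \ref{disc}. Hence $\ol{h}$ factors through a morphism
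\[
 \ol{h} \colon \cE^{\circ} \to N_{m+1} .
\]

We prove the claim 1. Since $N$ is quasi-compact and open, it is stable under $U^{m+1}$ for large $m$. For $a \in U^m$, the open and closed subspace $N \cap a^{-1}N$ of $N$ contains $N^{\circ}$ by \eqref{ends}. It equals $N$ by Lemma \ref{Hartogs}.1. So $N$ is stable under $U^m$, and the claim follows by descending induction.

We prove the claim 2. Since $U^r$ is a pro-$p$ group, we have
\[
 H^i(N,L)=\varinjlim_{m \geq r}H^i(N_m,L), \qquad H^i(N_m,L)=H^i(N,L)^{U^m} .
\]
Let $i<c$, $m \geq r$ and $x \in H^i(N_{m+1},L)$. By descending induction, it suffices to show that $a^*x=x$ for $a \in U^m$. The composite of $\ol{h}$ with $N_{m+1} \to N_m$ factors through $\cE^{\circ}/\Delta_m \simeq N^{\circ} \times \bD^{n-1}$. We apply Lemma \ref{homotopy}.1 to this product and its zero section, and pull the result back to $\cE^{\circ}$. We obtain an isomorphism $\ol{h}^*L \simeq f^*(L|_{N^{\circ}})$, which restricts to the canonical identification along every $\sigma_a$. By Lemma \ref{homotopy}.2 and Proposition \ref{disc}, each of the maps
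\[
 \sigma_a^* \colon H^i(\cE^{\circ},\ol{h}^*L) \to H^i(N^{\circ},L)
\]
is the inverse of $f^*$. So these maps coincide, and \eqref{ends} shows that $a^*x$ and $x$ have the same restriction to $N^{\circ}$. Hence $a^*x=x$ by Lemma \ref{Hartogs}.2.

We prove the claim 3. Let $\cP$ and $\cP'$ be $H$-torsors on $N_r$, and put $I=\Isom(\cP,\cP')$. The direct image of $\bF_{\ell}$ from $I$ is a $p'$-local system for $\ell \neq p$. By the claim 2 with $i=0$, the open and closed subspaces of $I$ correspond bijectively to those of $I \times_{N_r}N$. The sections are those of degree one, so the functor is fully faithful.

Now assume that $n \geq 3$. An $H$-torsor on $N$ comes from a torsor $\cP$ on $N_{m+1}$ for some $m \geq r$. It suffices to show that $\cP$ descends to $N_m$. Let $a \in U^m$. Lemma \ref{homotopy}.1 for $\ol{h}^*\cP$ gives $\sigma_a^*\ol{h}^*\cP \simeq \sigma_1^*\ol{h}^*\cP$. By \eqref{ends}, this is an isomorphism $a^*\cP \simeq \cP$ over $N^{\circ}$. It extends over $N$ by Lemma \ref{Hartogs}.3, and then descends to $N_{m+1}$ by the full faithfulness.

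The quasi-compact rigid space $N_{m+1}$ has finitely many connected components. Their inverse images in $N$ are blocks, so each of them is stable under $\Delta_m$ by the claim 1. We may therefore assume that $N_{m+1}$ is connected. Then $\Aut(\cP)$ is isomorphic to a subgroup of $H$. Let $\wt{\Delta}$ be the group of the pairs of an element of $\Delta_m$ and an $H$-equivariant lift of it to $\cP$. We have shown that the sequence
\[
 1 \to \Aut(\cP) \to \wt{\Delta} \to \Delta_m \to 1
\]
is exact. Since $\Aut(\cP)$ is a $p'$-group and $\Delta_m$ is a $p$-group, a Sylow $p$-subgroup of $\wt{\Delta}$ maps isomorphically onto $\Delta_m$. It gives a descent datum on $\cP$ for the $\Delta_m$-torsor $N_{m+1} \to N_m$.
\end{proof}

\subsection{Main theorem}
\begin{thm}\label{main}
Let $G \subset \iSL_n(K)$ be a closed subgroup and $r \geq 1$.
\begin{enumerate}
\item If $n \geq 3$, the functors
\[
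 \Tors([\Sigma_1/G],H) \to \Tors([\Sigma_r/G],H) \to \Tors([\cM/G],H)
\]
are equivalences for every $p'$-group $H$.
\item For a $p'$-local system $L$ on $[\Sigma_r/G]$ and $m \geq r$, the maps
\[
 H^i([\Sigma_r/G],L) \to H^i([\Sigma_m/G],L) \to H^i([\cM/G],L)
\]
are bijective for $i<c$.
\end{enumerate}
\end{thm}
\begin{proof}
It suffices to treat the morphism $[\cM/G] \to [\Sigma_r/G]$ for every $r$.

Assume first that $G=1$. Let $V$ be standard. By Lemma \ref{block} and Proposition \ref{local}, the morphism $\cM_V \to \cM_V/U^r$ induces an equivalence on $H$-torsors if $n \geq 3$. By the same results, the cone of
\[
 R\Gamma(\cM_V/U^r,L) \to R\Gamma(\cM_V,L)
\]
has no cohomology in degrees less than $c$. The $\cM_{V_j}$ form a $U^1$-stable open covering of $\cM$, and all their intersections are of the form $\cM_V$ with $V$ standard. The claim 1 follows by gluing torsors. The claim 2 follows from the \v{C}ech spectral sequence applied to the cones.

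Let $T$ be a profinite set, and $N$ a block. Then $N \times T$ and $N_r \times T$ are cofiltered limits of finite disjoint unions of copies of $N$ and $N_r$. So Proposition \ref{local}.2 and \ref{local}.3 hold also for $N \times T \to N_r \times T$, with $L$ pulled back from $N_r$. The argument above then applies to $\cM \times T \to \Sigma_r \times T$. It applies also to $T=G^j$ for $j \geq 0$, which is a disjoint union of profinite sets. The spaces $\cM \times G^j$ and $\Sigma_r \times G^j$ form the \v{C}ech nerves of $\cM \to [\cM/G]$ and $\Sigma_r \to [\Sigma_r/G]$. The general case follows by descent of torsors and by the descent spectral sequence.
\end{proof}

\begin{cor}\label{pi1}
Assume that $n \geq 3$.
\begin{enumerate}
\item We have $\pi_1^{(p')}(\cM) \simeq \pi_1^{(p')}(\Sigma_m) \simeq \ker(\pi_1^{(p')}(\Omega) \to D^1/U^1)$ for all $m \geq 1$.
\item Let $G \subset \iSL_n(K)$ be a compact open subgroup. Then the action of $U^1$ on the Lubin-Tate space $\cM/G$ lifts to every Galois covering of degree prime to $p$.
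\end{enumerate}
\end{cor}
\begin{proof}
The claim 1 follows from Theorem \ref{main}.1 for the trivial group, because $\Sigma_1 \to \Omega$ is a connected Galois covering whose group $D^1/U^1$ is a $p'$-group. In the claim 2, the covering is pulled back along the $U^1$-invariant morphism $\cM/G \to [\Sigma_1/G]$ by Theorem \ref{main}.1.
\end{proof}

\section{Application to ball quotients}\label{App}
In this section, we assume that $K$ has characteristic zero, and fix an isomorphism of fields $\bfC \simeq \mathbb{C}$. Let $\Gamma \subset \iSL_n(K)$ be a torsion-free cocompact lattice. By \cite{Mus} and \cite{Kur}, the quotient $\Omega/\Gamma$ is a smooth projective variety with ample canonical bundle, whose Chern numbers are proportional to those of $\bP^{n-1}$. Hence it is a ball quotient over $\mathbb{C}$ by \cite{Yau}. So are its connected finite \'etale coverings $X_m=\Sigma_m/\Gamma$. Let $\Lambda_m \subset \mathit{PU}(n-1,1)$ be the topological fundamental group of $X_m(\mathbb{C})$, for compatible base points. We write $\widehat{\Lambda}_m$ for its profinite completion.

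\begin{thm}\label{ball}
Assume that $n \geq 3$, and let $m \geq 1$.
\begin{enumerate}
\item The restriction $\Hom(\Lambda_1,H) \to \Hom(\Lambda_m,H)$ is bijective for every $p'$-group $H$.
\item The map $H_i(\Lambda_m,\bZ[1/p]) \to H_i(\Lambda_1,\bZ[1/p])$ is bijective for $i<c$.
\item If $n$ is a prime number, this map is bijective for all $i \neq n-1$, and is a split surjection with free kernel for $i=n-1$.
\end{enumerate}
\end{thm}
\begin{proof}
The finite \'etale coverings of $X_m$ and its cohomology with finite coefficients are the same in the rigid analytic, the algebraic and the complex analytic categories. So the claim 1 is Theorem \ref{main}.1 for $G=\Gamma$.

We lift a triangulation of $X_1(\mathbb{C})$ to $X_m(\mathbb{C})$. Since $U^1/U^m$ is a $p$-group, the chain complex of $X_m(\mathbb{C})$ over $\bZ[1/p]$ is the direct sum of that of $X_1(\mathbb{C})$ and a bounded complex $C_{\bullet}$ of finite free modules. By Theorem \ref{main}.2, we have $H_i(C_{\bullet} \otimes \bF_{\ell})=0$ for $i<c$ and every prime number $\ell \neq p$. Hence $H_i(C_{\bullet})=0$ for $i<c$. This is the claim 2.

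If $n$ is a prime number, then $c=n-1=\dim X_m$. The decomposition is orthogonal for the Poincar\'e duality, so $H_i(C_{\bullet} \otimes \bF_{\ell})=0$ for all $i \neq n-1$ and $\ell \neq p$. By the universal coefficient theorem, $H_i(C_{\bullet})$ vanishes for $i \neq n-1$ and is torsion-free for $i=n-1$. This is the claim 3.
\end{proof}

\begin{cor}
Assume that $n \geq 3$. Let $\mathcal{N}$ be the kernel of the surjection $\widehat{\Lambda}_1 \to U^1$. Then the natural map $\mathcal{N}^{(p')} \to \widehat{\Lambda}_1^{(p')}$ is an isomorphism. In particular, the extension of $U^1$ by $\mathcal{N}^{(p')}$ obtained from $\widehat{\Lambda}_1$ is a direct product.
\end{cor}
\begin{proof}
We have $\mathcal{N}=\bigcap_m\widehat{\Lambda}_m$. So the set of the continuous homomorphisms from $\mathcal{N}$ to a finite group $H$ is $\varinjlim_m\Hom(\Lambda_m,H)$, and the first claim follows from Theorem \ref{ball}.1. The inverse isomorphism gives a retraction of the extension onto $\mathcal{N}^{(p')}$, which proves the second claim.
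\end{proof}

\begin{rem}
The assumption $n \geq 3$ in Theorem \ref{main}.1 cannot be removed. For $n=2$, the $X_m$ are curves whose genera tend to infinity. In this case $Z_m$ is a divisor in $\bP_k^1$, and Lemma \ref{Hartogs}.3 is not available. For odd $p$, the affinoids of \cite{IT} with the reduction $z^q-z=y^2$ lie above $Z_1$.
\end{rem}

\end{document}
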